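\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{cex}[thm]{Counterexample}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
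\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Esc}{Esc}

\begin{document}
\title[Standard dimension of divergent trajectories]{The Standard Dimension of Divergent Trajectories for a General Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every diagonal flow on the space of lattices of rank at least three, we find the Hausdorff and packing dimensions, in the standard metric, of the set of divergent trajectories. We also find these dimensions for weighted singular matrices of any size and any weights, and for trajectories that spend a given proportion of time in the cusp. This proves a conjecture of Solan for divergent trajectories. We show that the conjecture is false for general templates.
\end{abstract}
\maketitle

\section{Introduction}
A diagonal one-parameter group $g_t\subset\SL_d(\RR)$ acts on the space $X_d$ of unimodular lattices in $\RR^d$. Dani \cite{Da} showed that its divergent trajectories encode singular systems of linear forms. Cheung \cite{Ch} found their Hausdorff dimension for one flow on $X_3$, and the table records the later progress. The flow has expansion rates $a_1\ge\dots\ge a_m$ and contraction rates $b_1\ge\dots\ge b_n$, each list summing to $1$. The codimension is that of the singular $m\times n$ matrices.

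\begin{center}\small
\begin{tabular}{||c c c c c||}
\hline
Paper & size & weights & codimension & remarks\\
\hline\hline
\cite{Ch}, \cite{CC} & $n=1$ & equal & $m/(m+1)$ &\\
\hline
\cite{KKLM}, \cite{DFSU} & any & equal & $mn/(m+n)$ &\\
\hline
\cite{LSST} & $m=2$, $n=1$ & any & $1/(a_1+1)$ &\\
\hline
\cite{KP}, \cite{YZ} & $n=1$ & any & $1/(a_1+1)$ &\\
\hline
\cite{Mi} & $n=1$ & any & $1/(a_1+1)$ & packing; escape of mass\\
\hline
\cite{AG} & any & any & $\ge\min(ma_m,nb_n)/(a_1+b_1)$ & packing\\
\hline
\end{tabular}
\end{center}

\medskip
All the exact results concern either vectors or equal weights. On general homogeneous spaces the codimension is known to be positive \cite{GS}.

Solan \cite{So} extended the variational principle of Das, Fishman, Simmons and Urba\'nski \cite{DFSU} to all diagonal flows. His theorem measures subsets of the full expanding group with a non-standard metric adapted to the flow, and gives only bounds in the standard metric. He conjectured that his upper bound is attained \cite[Conjecture 3.2]{So}, and asked about smaller subgroups \cite[Question 3.3]{So}. The case of weighted singular matrices is raised in \cite[Section 5.7]{DFSU}, and these problems are listed as open in \cite{YZ}.

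Here we find the standard dimension of the divergent trajectories for every flow, both in the full expanding group and among matrices. List the sums $a_i+b_l$ in decreasing order. \emph{The codimension is the number of terms needed to reach the total $1$, the last term being counted fractionally.}

\subsection{Structural Exposition}
Section \ref{sec:prelim} states the results, and Section \ref{sec:further} describes what is left open. Section \ref{sec:upper} proves the upper bound with a height function.

The lower bound comes from a random trajectory made of excursions into the cusp, each carried by one short vector (Section \ref{sec:random}). A Euclidean ball stops restricting the fast entries of a matrix before it stops restricting the slow ones. Hence many sequences of short vectors compete for the same ball, and we must count them. In Section \ref{sec:boxes} we show that the lattices along the trajectory have few points in certain thin boxes. In Section \ref{sec:compete} we deduce the bound on the competitors, and in Section \ref{sec:dim} we compute the dimension. Section \ref{sec:zero} treats zero weights and passes to the full expanding group.

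\subsubsection{Earlier ideas}
Contracted height functions come from \cite{EMM}, and their use for singular matrices from \cite{KKLM}. Excursions of a single vector underlie the extremal templates of \cite{DFSU,So}. For weighted vectors, \cite{LSST,YZ} control diagonally rescaled lattices along the construction, and \cite{Mi} produces excursions from thin slabs of parameters. Our formula has the shape of Falconer's formula for generic self-affine sets \cite{Fa}. The main new ingredients are the height function of Section \ref{sec:upper} and the arguments of Sections \ref{sec:boxes} and \ref{sec:compete}.

\subsubsection{Dependencies}
The proofs use only classical geometry of numbers and dimension theory. Section \ref{sec:upper} is independent of the lower bound.

\section{Preliminaries}\label{sec:prelim}
\subsection{The Flow}
After permuting coordinates and rescaling time, every nontrivial diagonal flow has the form
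\[g_t=\diag(e^{a_1t},\dots,e^{a_mt},e^{-b_1t},\dots,e^{-b_nt}),\qquad d=m+n,\]
where $a_1\ge\dots\ge a_m>0$, $b_1\ge\dots\ge b_n\ge0$ and $\sum a_i=\sum b_l=1$. We write vectors as $w=(x,y)\in\RR^m\times\RR^n$, and denote the two parts by $x(w)$, $y(w)$ when needed. The maximum norm of a vector or a matrix is $|\cdot|$, and $\lambda_1(L)$ is the least norm of a nonzero vector in $L$.

Let $H=\{h:g_{-t}hg_t\to\mathrm{Id}\text{ as }t\to\infty\}$ be the expanding group. It contains the group $U\cong M_{m\times n}(\RR)$ of maps $u_A(x,y)=(x+Ay,y)$. We have $g_tu_Ag_{-t}=u_{A^{[t]}}$, where
\[A^{[t]}_{il}=e^{\zeta_{il}t}A_{il},\qquad \zeta_{il}=a_i+b_l,\qquad \textstyle\sum_{i,l}\zeta_{il}=d.\]
Similarly put $y^{[t]}=(e^{-b_lt}y_l)_l$. Passing to the dual lattice and exchanging the two blocks replaces $(m,n,a,b,A)$ by $(n,m,b,a,-A^{\mathsf T})$, and preserves compactness.

\begin{de}
Let $G$ be $U$ or $H$, let $\Lambda\in X_d$ and $0<p\le1$. The set $\Sing(G,\Lambda)$ consists of the $h\in G$ with $\lambda_1(g_th\Lambda)\to0$. The set $\Esc_p(G,\Lambda)$ consists of the $h\in G$ such that for every $\eps>0$,
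\[\liminf_{t\to\infty}\tfrac1t\Leb\{s\in[0,t]:\lambda_1(g_sh\Lambda)<\eps\}\ge p.\]
\end{de}
Thus $\Sing\subseteq\Esc_1$. For $b_n>0$, the set $\Sing(U,\ZZ^d)$ is the set of $(a,b)$-singular matrices.

\subsection{Results}
Let $\zeta_{(1)}\ge\zeta_{(2)}\ge\cdots$ be the $mn$ numbers $\zeta_{il}$. Choose $k\ge0$ with $\sum_{\nu\le k}\zeta_{(\nu)}<p\le\sum_{\nu\le k+1}\zeta_{(\nu)}$, and put
\begin{equation}\label{eq:kappa}
\kappa(p)=k+\frac{p-\zeta_{(1)}-\dots-\zeta_{(k)}}{\zeta_{(k+1)}}=\max_{\theta\ge0}\Big(p\theta-\sum_{i,l}(\zeta_{il}\theta-1)^+\Big).
\end{equation}
The maximum is attained at $\theta_p=1/\zeta_{(k+1)}$. All dimensions below refer to Riemannian metrics.

\begin{thm}[General flows]\label{thm:H}
Let $d\ge3$, $\Lambda\in X_d$ and $0<p\le1$. The Hausdorff and packing dimensions of $\Esc_p(H,\Lambda)$ both equal $\dim H-\kappa(p)$. Those of $\Sing(H,\Lambda)$ both equal $\dim H-\kappa(1)$. The corresponding sets of lattices in $X_d$ have the same codimensions.
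\end{thm}

\begin{thm}[Weighted matrices]\label{thm:U}
Assume in addition that $b_n>0$. The Hausdorff and packing dimensions of $\Esc_p(U,\Lambda)$ both equal $mn-\kappa(p)$, and those of $\Sing(U,\Lambda)$ both equal $mn-\kappa(1)$. In particular, the set of $(a,b)$-singular matrices has dimension $mn-\kappa(1)$.
\end{thm}

\begin{ex}
In all the exact cases of the table, $\kappa(1)=1/(a_1+b_1)$. This is not so in general. For $a=b=(0.4,0.2,0.2,0.2)$ we get $\kappa(1)=4/3$, whereas $1/(a_1+b_1)=5/4$.
\end{ex}

\begin{remark}
Theorem \ref{thm:U} needs $b_n>0$. For $a=(1)$ and $b=(1,0)$, the set $\Sing(U,\ZZ^3)$ is $\mathbb Q\times\RR$.
\end{remark}

We now compare with \cite{So}. The exponents of $H$ are the $\zeta_{il}$ and the positive differences $a_i-a_{i'}$, $b_l-b_{l'}$. The first row and the first column of $(\zeta_{il})$ each sum to more than $1$. Hence
\begin{equation}\label{eq:slow}
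1/\theta_p\ge\max(a_1+b_n,\,a_m+b_1)\ge\text{each of these differences}.
\end{equation}
Let $D$ be the sum of the exponents of $H$. Let $\overline F$ be the piecewise linear function that sends the sum of the $k$ smallest exponents to $k$. Solan's conjecture states that for each family of templates closed under equivalence, the corresponding subset of $H$ has standard dimension $\overline F(\sup\Delta_0)$. Here $\Delta_0$ is the average local entropy of a template \cite[Definition 2.30]{So}. For divergent trajectories $\sup\Delta_0=D-1$ \cite[Theorem 2.31, Corollary 2.32]{So}, and $\overline F(D-1)=\dim H-\kappa(1)$ by \eqref{eq:slow}. So Theorem \ref{thm:H} proves the conjecture in this case. The full conjecture is false.

\begin{cex}\label{cex}
We use the conventions of \cite{So}, with $g_t=\diag(e^{-2t},e^{-t},e^{3t})$. The exponents are $1,4,5$. Take the template with heights $(0,-2t,-t,0)$ for $t\ge0$, whose only nontrivial multiset is $\{-2\}$. It has $\Delta_0=4$, so the conjectured dimension for its equivalence class is at least $\overline F(4)=7/4$.

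If $h\Lambda$ matches this template, then $\lambda_1(g_th\Lambda)\ll e^{-2t}$. Since $|g_tw|\ge e^{-2t}|w|$, only finitely many $w\in h\Lambda$ can realize this bound. One of them does so for arbitrarily large $t$, and so lies in $\RR e_1$. For each nonzero $v\in\Lambda$, the set $\{h\in H:hv\in\RR e_1\}$ is empty or a coset of a one-dimensional subgroup. So the true dimension is at most $1$.
\end{cex}

\subsection{Notations}
Implied constants in $\ll$, $\asymp$ and $O(\cdot)$ may depend on the weights, on $p$, and on auxiliary constants fixed beforehand. When a large parameter $T$ is present, $E\lea E'$ means $E\le T^{O(1)}E'$. We put $Q=\{A:|A|\le1\}$. Volume in $\RR^d$ is normalized so that $[-1,1]^d$ has volume $1$. The symbol $\#^*$ counts nonzero points.

\subsection{Lattice Points}
Let $L\in X_d$ have successive minima $\lambda_k$ with respect to a symmetric convex body $K$. Let $\lambda_k^*$ be those of $L^*$ with respect to the polar body. The existence of a reduced basis, Minkowski's second theorem and Mahler's transference theorem \cite[Chapter VIII]{Ca} give
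\begin{equation}\label{eq:mink}
\#(L\cap rK)\asymp\prod_k\max(1,r/\lambda_k),\qquad\prod_k\lambda_k\asymp\frac1{\vol K},\qquad\lambda_k\lambda^*_{d+1-k}\asymp1.
\end{equation}
\begin{lem}\label{lem:count}\leavevmode
\begin{enumerate}[label=\emph{(\alph*)}]
\item For $C\ge1$, each translate of $CK$ contains $\ll C^d\#(L\cap K)$ points of $L$.
\item If $\vol K\le1$ and $r\le1$, then $\#(L\cap K)\ll r^{1-d}\#(L\cap rK)$.
\item If $\#(L\cap K)\le M$, then $\#^*(L\cap rK)\ll(rM)^d$ for all $r>0$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply \eqref{eq:mink}. In (a), differences of the points lie in $2CK$. In (b), $\lambda_d\gg1$. In (c), $\lambda_1\ge1/M$.
\end{proof}

\section{Further Research}\label{sec:further}
We do not obtain a formula in the standard metric for an arbitrary family of templates. In Counterexample \ref{cex} one rational line persists forever and confines the entropy to a single exponent. In our construction each short vector is replaced after a time $o(t)$.
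\begin{ques}
Does Solan's formula hold for templates whose nontriviality intervals near time $t$ have length $o(t)$, and whose local entropy has a limiting average?
\end{ques}
It would also be natural to look for the analogue of \eqref{eq:kappa} in other semisimple groups.

\section{The Upper Bound}\label{sec:upper}
\subsection{A Height Function}
Let $\Omega=\{|y|\le1,\ |x|\le1+2d|y|\}$ and define
\[\psi(w)=\one_\Omega(w)\prod_{i=1}^m\frac1{\max(|x_i|,|y|)},\qquad f(L)=\sum_{0\ne w\in L}\psi(w)\in[0,\infty].\]
Define $f^*(L)$ in the same way from $L^*$, with the blocks exchanged, and put $\phi=f+f^*$. Note that $\phi(L)\ge1/\lambda_1(L)$ when $\lambda_1(L)\le1$.

\begin{lem}\label{lem:height}
Let $\delta>0$ and let $A$ be uniform in $Q$. For every large $S$ there is $C$ such that $\EE\,\phi(g_Su_AL)\le e^{-(1-\delta)S}\phi(L)+C$ for all $L\in X_d$.
\end{lem}
\begin{proof}
We use only that the weights are nonnegative, that both lists sum to $1$, and that one of $a_m,b_n$ is positive. So our estimates for $f$ apply to $f^*$ as well.

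Let $w\in\Omega$. If $|x_i|\ge2d|y|$, then $|x_i+(Ay)_i|\ge|x_i|/2$. Otherwise $x_i+(Ay)_i$ has density at most $1/|y|$ on $[-3d|y|,3d|y|]$, and $|y^{[S]}|\ge e^{-S}|y|$. In both cases
\[\EE\,\frac1{\max(e^{a_iS}|x_i+(Ay)_i|,\,|y^{[S]}|)}\ll\frac{Se^{-a_iS}}{\max(|x_i|,|y|)}.\]
The rows of $A$ are independent, so $\EE\,\psi(g_Su_Aw)\ll S^me^{-S}\psi(w)$.

Let $w\notin\Omega$. If $|y|\le1$, then $|x+Ay|>1+d|y|$, and so $g_Su_Aw\notin\Omega$ for large $S$. Thus a vector entering $\Omega$ has $|y|>1$. Its norm and its new value of $\psi$ are then bounded in terms of $S$. Put $\alpha(L)=\#(L\cap[-1,1]^d)$. By \eqref{eq:mink} we have $\alpha(L^*)\asymp\alpha(L)$, and therefore
\[\EE\,\phi(g_Su_AL)\le O(S^de^{-S})\phi(L)+C_S\,\alpha(L).\]

It remains to show that $\phi/\alpha\to\infty$ as $\lambda_1\to0$. We have $\psi(w)\ge|w|^{-m}$ for $|w|\le1$. Hence
\[f(L)\gg\sum_{r}r^{-m}\#(L\cap[-r,r]^d),\]
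where $r$ runs over the powers of $2$ in $[\lambda_1,1]$. If $\lambda_{m+1}\ge1$, each term is $\gg\alpha(L)$ by \eqref{eq:mink}, so $f\gg\alpha\log(1/\lambda_1)$. Otherwise $\lambda^*_{n+1}\gg1$, and likewise $f^*\gg\alpha\log(1/\lambda_1^*)$. Finally, $\lambda_1^*\to0$ as $\lambda_1\to0$.
\end{proof}

\begin{lem}\label{lem:dev}
For $0<q\le1$ and $\delta>0$ there are $S,\eps>0$ with the following property. For all $L$ and $N$, the set of $A\in\frac12Q$ such that $\lambda_1(g_{kS}u_AL)<\eps$ for at least $qN$ integers $k\in[1,N]$ has measure $\ll(1+\phi(L))e^{-(q-\delta)SN}$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:height} with $\delta/2$. Put $\vartheta=e^{-(1-\delta/2)S}$, $R=1+C/\vartheta$ and $\tilde\phi=\max(\phi,R)$. Let $\omega=\vartheta^{-1}$ where $\phi>R$, and $\omega=1$ elsewhere. Then
\[\EE\,(\omega\tilde\phi)(g_Su_AL)\le\vartheta^{-1}(\vartheta\phi(L)+C)+R\le3\tilde\phi(L).\]
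Consider the walk $L_k=g_Su_{A_k}L_{k-1}$, with $L_0=L$ and independent uniform $A_k\in Q$. By iteration, the probability that $\phi(L_k)>R$ for at least $qN$ indices $k\le N$ is at most $3^N\vartheta^{qN}\tilde\phi(L)$. For large $S$ this is at most $e^{-(q-\delta)SN}\tilde\phi(L)$.

The sum $A=\sum_kA_k^{[-(k-1)S]}$ has density $2^{-mn}$ on $\frac12Q$, because the terms with $k\ge2$ add up to an element of $\frac12Q$. Also $g_{kS}u_AL$ differs from $L_k$ by a bounded element of $U$. It remains to take $\eps$ small in terms of $R$.
\end{proof}

\subsection{Covering}
Let $G$ be $U$ or $H$, and suppose that $h\mapsto\phi(h\Lambda)$ is locally bounded on $G$. Fix $q<p$, $\delta>0$ and a compact subset of $G$. Let $Y_N(\eps)$ consist of the $h$ in this subset with $\lambda_1(g_{kS}h\Lambda)<\eps$ for at least $qN$ indices $k\le N$. Put $t=NS$. Integrating Lemma \ref{lem:dev} over the lattices $h\Lambda$ shows that $Y_N(\eps)$ has Haar measure $\ll e^{-(q-\delta)t}$.

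Let $B$ be a compact neighborhood of the identity in $G$. For small $\eps'$, the set $g_{-t}Bg_t\cdot Y_N(\eps')$ lies in $Y_N(\eps)$, defined with a larger compact subset. A maximal disjoint family therefore gives a cover of $Y_N(\eps')$ by $\ll\exp((\sum\zeta-q+\delta)t)$ right translates of $g_{-t}B^{-1}Bg_t$. Here $\zeta$ runs over the exponents of $G$. Put $s=t/\theta_p$. Each translate is covered by $\ll\prod_\zeta\max(1,e^{s-\zeta t})$ balls of radius $e^{-s}$. The total number of balls is $\ll e^{\sigma s}$, where
\[\sigma=\dim G-(q-\delta)\theta_p+\sum_\zeta(\zeta\theta_p-1)^+.\]
By \eqref{eq:kappa} and \eqref{eq:slow}, $\sigma\to\dim G-\kappa(p)$ as $q\to p$ and $\delta\to0$. Each point of $\Esc_p(G,\Lambda)$ in our compact set lies in $\bigcap_{N\ge N_0}Y_N(\eps')$ for some $N_0$, and these intersections have upper box dimension at most $\sigma$. So the packing dimension of $\Esc_p(G,\Lambda)$ is at most $\dim G-\kappa(p)$.

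We now remove the assumption on $\Lambda$. Suppose $G=U$ and $b_n>0$. Replace $\Lambda$ by $g_t\Lambda$ with $t$ large. Then its nonzero vectors with $y=0$, which are fixed by $U$, lie outside $\Omega$. The same holds for the dual lattice. So $\phi(u_A\Lambda)$ is locally bounded.

For $G=H$, the assumption holds if $\Lambda$ has no nonzero vector with $y=0$ and $\Lambda^*$ has none with $x=0$. Such lattices are dense. Let $H^{-0}$ be the group of $z$ for which $g_tzg_{-t}$ is bounded for $t\ge0$. For every $\Lambda$, the map
\begin{equation}\label{eq:chart}
H^{-0}\times H\to X_d,\qquad(z,h)\mapsto zh\Lambda,
\end{equation}
is a local diffeomorphism, and the behavior of the trajectory that we study does not depend on $z$. Each point of $X_d$ lies in such a chart based at a lattice satisfying the assumption. This gives the upper bound in $X_d$. Using \eqref{eq:chart} again, we get it in every $H$-orbit.

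\section{A Random Trajectory}\label{sec:random}
From now on we assume $n\ge2$, passing to dual lattices if $n=1$. Until Section \ref{sec:zero} we also assume $b_n>0$. The latter is used only in Subsection \ref{sub:process} and in Eq.~\eqref{eq:far}.

\subsection{Directions}
Fix vectors $\mathbf y_1,\dots,\mathbf y_n\in\RR^n$ of norm $1/2$ such that all square minors of the matrix they form are nonzero. Extend the sequence periodically, fix a small $\delta_0>0$, and put
\[\cB_j(\delta)=\{(x,y):|x|\le\delta,\ |y-\mathbf y_j|\le\delta\}.\]
We say that $y$ has \emph{type $j$} if $|y-\mathbf y_j|\le3\delta_0$. All minors formed from vectors whose types are distinct modulo $n$ are $\asymp1$ in absolute value, uniformly for small $\delta_0$. This includes the single coordinates.

\begin{lem}\label{lem:det}
Let $0\le k_1<\dots<k_r$ be bounded integers and let $1\le l_1<\dots<l_r\le n$. Let $y_k$ have type $j-k$, and let $\sigma_k=kT+O(1)$. The minor of the vectors $y_{k_\nu}^{[\sigma_{k_\nu}]}$ in the coordinates $l_1,\dots,l_r$ is $\ll\exp(-T\sum_\nu k_\nu b_{l_\nu})$. If the $k_\nu$ are consecutive and $T$ is large, it has this order of magnitude.
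\end{lem}
\begin{proof}
Expand the determinant. By the rearrangement inequality, the largest terms come from the permutations that exchange only coordinates with equal $b_l$. Their sum is the stated exponential, times a factor $\asymp1$, times a product of minors of the $y_k$. The other terms are exponentially smaller.
\end{proof}

\subsection{Slabs}
Let $v\in s\cB_j(3\delta_0)$, where $T^{-O(1)}\le s\le\eps\le T$. Define
\[\Sigma(v,\eps)=\{A\in Q:\ \eps/2\le e^{pa_iT}x_i(u_Av)\le\eps\text{ for all }i\}.\]
For $A$ in this slab, $|g_tu_Av|\le\eps$ for $0\le t\le pT$. Put $\hat v=v/\|y(v)\|_2$ and $\vartheta=\eps/\|y(v)\|_2$, so that $1\ll\vartheta\lea1$. The slab is thin and passes near the center of $Q$. Hence its measure is $\asymp\vartheta^me^{-pT}$.

Write each vector as
\[w=\xi\hat v+(x^\perp,y^\perp),\qquad y^\perp\perp y(v),\]
and put $R_i(w)=\max(|y^\perp|,\,|\xi|\vartheta e^{-pa_iT})$.

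\begin{lem}\label{lem:prob}
Let $A$ be uniform in $\Sigma(v,\eps)$ and let $W_i>0$. Then
\[\PP\big(|x_i(u_Aw)|\le W_i\text{ for all }i\big)\ll\prod_i\frac{W_i}{W_i+R_i}\,\one\big[|x_i^\perp|\ll W_i+R_i\big].\]
\end{lem}
\begin{proof}
The rows are independent. Row $i$ is determined by its component $\alpha$ orthogonal to $y(v)$ and by $\chi=e^{pa_iT}x_i(u_Av)/\eps$. The pair $(\alpha,\chi)$ is uniform on a bounded set of measure $\asymp1$. We have
\[x_i(u_Aw)=x_i^\perp+\alpha\cdot y^\perp+\xi\vartheta e^{-pa_iT}\chi.\]
This variable is within $O(R_i)$ of $x_i^\perp$ and has density $\ll1/R_i$.
\end{proof}

\subsection{Joining Two Excursions}
Fix a large constant $C_0$. Call a lattice \emph{$T$-dense} if it has a fundamental domain on which $|y_l|\le T^{-d-2}$ whenever $b_l=0$, and on which all other coordinates are at most $T^{C_0}$ in absolute value.

\begin{lem}\label{lem:join}
Let $T$ be large, and let $L$ be $T$-dense with $\lambda_1(L)\ge\frac12T^{-d-1}$. Let $v\in s\cB_j(3\delta_0)$ be primitive in $L$, where $s\le\eps$ and $1/T\le\eps\le T$. Put $\eps'=1/(T+1)$ and $r=\eps'^{\,d+1}$. Let $A$ be uniform in $\Sigma(v,\eps)$ and put $L'=g_Tu_AL$. With probability $\gea1$ we have
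\begin{equation}\label{eq:join}
A\in\tfrac12Q,\qquad\lambda_1(L')\ge r,\qquad L'\cap\eps'\cB_{j+1}(\delta_0)\ne\emptyset.
\end{equation}
\end{lem}
\begin{proof}
Let $Z=\one[A\in\frac12Q]\cdot\#(L'\cap\eps'\cB_{j+1}(\delta_0))$ and $N=\#^*(L'\cap[-r,r]^d)$.

\textbf{Step 1: $\EE Z\gg\eps'^d$.}
Put $\rho=\eps'e^{b_1T}$. Consider the $w\in L$ with $|y^{[T]}-\eps'\mathbf y_{j+1}|\le\delta_0\eps'$ and $|x|\le\delta_0\rho$. By $T$-density there are $\gg\eps'^ne^T\rho^m$ of them. They have $|y|\asymp\rho$. By Lemma \ref{lem:det} in the first two coordinates, the angle between $\RR y$ and $\RR y(v)$ is bounded below, independently of $\delta_0$. So for small $\delta_0$, the equations $x(u_Av)=x(u_Aw)=0$ have a solution in $\frac14Q$. Consequently $w$ contributes to $Z$ with probability $\gg\prod_i(\eps'e^{-a_iT}/\rho)$. Now sum over $w$.

\textbf{Step 2: $\EE N\ll r^d$.}
Multiples of $v$ do not contribute, since $|g_Tu_Av|\ge\eps/2>r$. For other $w$ we use Lemma \ref{lem:prob} with $W_i=re^{-a_iT}$, together with the condition $y\in Y=\{|y_l|\le re^{b_lT}\}$.

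First consider the $w$ with $|y^\perp|\ge CT^{C_0}$, where $C$ is a large constant. Moving $w$ by an element of the fundamental domain keeps $y$ in $2Y$. It also preserves, up to constants, the $R_i$ and the conditions $|x_i^\perp|\ll R_i$. So the sum over these $w$ is bounded by an integral:
\[\ll\int_{2Y}\int_{\RR^m}\prod_i\frac{W_i}{R_i}\one\big[|x_i^\perp|\ll R_i\big]\,dx\,dy\ll r^d.\]

Now let $|y^\perp|<CT^{C_0}$, and group the $w$ by the dyadic size $\rho$ of $1+|\xi|$. The last coordinate of $y$ shows that $\rho\lea e^{b_nT}\le e^{T/2}$. For each $\rho$, the number of $w$ with nonzero probability is
\[\lea\rho\prod_i\max(1,\rho e^{-pa_iT}).\]
Since $w\notin\RR v$ and $\lambda_1(L)\gea1$, we have $|(x^\perp,y^\perp)|\gea1$. So if the probability is nonzero, then $|y^\perp|\gea1$ or $\rho\gea e^{pa_mT}$.

In the first case $R_i\gea\max(1,\rho e^{-pa_iT})$, and the contribution is $\lea\rho e^{-T}$. In the second case $R_i\gg\rho e^{-pa_iT}$, and the contribution is
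\[\lea\rho\prod_i\max\big(e^{-(1-p)a_iT}\rho^{-1},\ e^{-a_iT}\big).\]
The factor with $i=m$ is $\lea e^{-a_mT}$. If another factor equals its first entry, it cancels $\rho$, and the contribution is $\lea e^{-a_mT}$. If not, the contribution is $\lea\rho e^{-T}$. There are $O(T)$ values of $\rho$, so the total is exponentially small.

\textbf{Step 3.}
If $N\ge1$, then $Z\ll r^{1-d}N$ by Lemma \ref{lem:count}(b). Hence $\EE(Z\one[N\ge1])\ll r=o(\eps'^d)$. If $N=0$, then $Z\ll r^{-d}$. Therefore $\PP(Z\ge1,\ N=0)\gg\eps'^dr^d$.
\end{proof}

\subsection{The Process}\label{sub:process}
Let $\Lambda\in X_d$. Choose a primitive $v\in\Lambda$ such that $y(v)$ is a positive multiple of a vector within $\delta_0$ of $\mathbf y_0$. Replacing $\Lambda$ by a lattice in $U\Lambda$, we may assume that $v\in s\cB_0(\delta_0)$ for some $s>0$. Let $j_0$ be a large multiple of $n$, and set
\[\Lambda_{j_0}=\Lambda,\quad v_{j_0}=v,\quad\eps_{j_0}=\max(1,s),\quad t_{j_0}=0.\]
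Put $t_{j+1}=t_j+j$, and $\eps_j=1/j$ for $j>j_0$.

Step $j$ has length $T=j$. As $b_n>0$, every lattice with $\lambda_1\ge T^{-d-1}$ is $T$-dense, by \eqref{eq:mink}. So we may choose $A_j$ uniformly among the elements of $\Sigma(v_j,\eps_j)$ that satisfy \eqref{eq:join}. Let $\Lambda_{j+1}=g_ju_{A_j}\Lambda_j$. Let $v_{j+1}$ be the primitive vector on the ray through a point of $\Lambda_{j+1}\cap\eps_{j+1}\cB_{j+1}(\delta_0)$, selected measurably. We call $v_j$ the \emph{marker} of step $j$. Let $\cA_j$ be the $\sigma$-algebra generated by the steps before $j$. With $T=j$, the process has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item $\Lambda_{j+1}=g_Tu_{A_j}\Lambda_j$ and $\lambda_1(\Lambda_j)\gea1$.
\item $v_j\in\Lambda_j\cap s_j\cB_j(3\delta_0)$, where $T^{-d-2}\le s_j\le\eps_j$.
\item Given $\cA_j$, the law of $A_j$ is $\lea$ the uniform probability measure on $\Sigma(v_j,\eps_j)$. In particular its density is $\lea e^{pT}$.
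\end{enumerate}
Put $S_j=\sum_{j_0\le\nu<j}A_\nu^{[-t_\nu]}$ and $S_\infty=\lim S_j$. Then $\Lambda_j=g_{t_j}u_{S_j}\Lambda$. Let $\bv_j\in\Lambda$ be the vector corresponding to $v_j$; we call it a marker too. The steps after $j$ have entries $O(e^{-\zeta_{il}j})$ when seen at time $t_j$. Hence for $j_0<j<k\le\infty$,
\begin{equation}\label{eq:marker}
|x_i(g_{t_j}u_{S_k}\bv_j)|\ll j^{-1}e^{-pa_ij},\qquad|y(g_{t_j}u_{S_k}\bv_j)|\le j^{-1}.
\end{equation}
Thus $\lambda_1(g_tu_{S_\infty}\Lambda)\ll1/j$ for $t_j\le t\le t_j+pj$. So $S_\infty\in\Esc_p(U,\Lambda)$, and $S_\infty\in\Sing(U,\Lambda)$ if $p=1$.

We shall often consider a bounded number of consecutive steps. Their lengths differ by $O(1)$, which affects only the implied constants.

\section{Balanced Boxes}\label{sec:boxes}
\begin{de}
A box $\{|y|\le Y,\ |x_i|\le X_i\text{ for all }i\}$ is \emph{balanced} if $\min_iX_i=Y$. We call $Y$ its \emph{width}.
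\end{de}

\begin{prop}\label{prop:boxes}
Let $\ell,\gamma>0$. For all large $j$, every balanced box $K$ of volume $1$ and width at least $e^{-\ell j}$ satisfies $\EE\,\#(\Lambda_j\cap K)\le e^{\gamma j}$.
\end{prop}

We will follow each lattice vector backward in time. A step affects it as an unconstrained step would, unless its $y$-part is almost parallel to that of the marker. Such vectors lie in tubes around the marker. The next lemma covers these tubes by wider balanced boxes, which allows an induction on the width.

\subsection{Covering a Tube}
\begin{lem}\label{lem:tube}
Let $0<c\le a_m/d$ and $k\ge1$. Suppose that $r=\min_iz_i\le-c$, that $nr+\sum_iz_i=0$, and that $\tau\le\rho\le r+kb_n$. Put
\[z_i'=\max(z_i-ka_i,\ \tau,\ \rho-pa_i),\qquad e_i=z_i'-(z_i-ka_i).\]
There is a balanced box $K'$, of volume $1$ and width at least $e^{(r+c)T}$, such that for every $\hat v$ with $|\hat v|\ll1$ the tube
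\[\{\xi\hat v+(x,y):\ |\xi|\le e^{\rho T},\ |y|\le e^{\tau T},\ |x_i|\le e^{z_i'T}\}\]
is covered by $\ll\exp(T\sum_ie_i)$ translates of $K'$.
\end{lem}
\begin{proof}
Note that $e_i\ge(\rho-z_i)^+$. Choose $i_0$ with $z_{i_0}=r$, and $i_1$ that minimizes $z_i'$. Let $K(s)$ be the balanced box of width $e^{sT}$ with $X_{i_1}=e^{sT}$ and $X_i=e^{\max(s,z_i')T}$ for $i\ne i_1$. Its volume is $e^{f(s)T}$, where
\[f(s)=(n+1)s+\sum_{i\ne i_1}\max(s,z_i').\]
Let $s$ be the least number with $s\ge\max(\tau,r+c)$ and $f(s)\ge0$. If $s\le0$, shrink the sides $X_i$, $i\ne i_1$, to obtain a balanced box $K'$ of volume $1$ and the same width. If $s>0$, let $K'=[-1,1]^d$. In both cases $\ll e^{f(s)T}$ translates of $K'$ cover $K(s)$.

Cut the tube along $\hat v$ and along the coordinate $i_1$. This covers it by $\ll e^{NT}$ translates of $K'$, where
\[N=(\rho-s)^++(z'_{i_1}-s)^++f(s).\]
We show that $N\le\sum e_i$, in three cases.

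\textbf{Case $z'_{i_1}\ge s$.}
Then $s\le z'_{i_0}\le\max(\rho,r)\le r+kb_n$. Since $nb_n\le1$,
\[N-\sum e_i=\max(\rho,s)+(n-1)s+\sum z_i-k\le n(r+kb_n)+\sum z_i-k\le0.\]

\textbf{Case $z'_{i_1}<s$ and $f(s)=0$.}
Then $N=(\rho-s)^+\le(\rho-r)^+\le e_{i_0}$.

\textbf{Case $z'_{i_1}<s$ and $f(s)>0$.}
Since $\tau\le z'_{i_1}$, we must have $s=r+c\le0$. As $f(s)>0$, some $i_2\ne i_1$ has $z'_{i_2}>s$. We have
\begin{align*}
(\rho-s)^+-e_{i_1}&\le(z_{i_1}-s)^+\le z_{i_1}-r,\\
\max(s,z'_{i_2})-e_{i_2}&\le z_{i_2}-a_m,\\
\max(s,z'_i)-e_i&\le z_i+c\qquad(i\ne i_1,i_2).
\end{align*}
Adding these and $(n+1)s=(n+1)(r+c)$ gives $N-\sum e_i\le(d-1)c-a_m<0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:boxes}}
Fix $c\le a_m/d$ with $dc<\gamma$. We prove by induction on $\nu\le\lceil\ell/c\rceil$ that
\begin{equation}\label{eq:ind}
\EE\,\#(\Lambda_j\cap K)\lea e^{dcT}
\end{equation}
whenever $j=T+O(1)$ and $K$ is balanced, of volume $1$ and width at least $e^{-\nu cT}$. For $\nu=1$ the box is covered by $\ll e^{dcT}$ unit cubes, and (P1) applies.

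Now let $K$ have width $e^{rT}$, with $r\le-c$, and sides $e^{z_iT}$. Put
\[X_i^k=e^{(z_i-ka_i)T},\qquad Y_l^k=e^{(r+kb_l)T},\]
and define
\[\Phi_k(w)=\prod_l\one\big[|y_l|\le T^{M_k}Y^k_l\big]\cdot\prod_i\frac{X_i^k}{X_i^k+|y|}\,\one\big[|x_i|\le T^{M_k}(X_i^k+|y|)\big].\]
The constants $M_0=0<M_1<\cdots$ increase fast enough for the estimates below. We have $\Phi_0\gg\one_K$. Put $E_k=\EE\sum_{w\in\Lambda_{j-k}}\Phi_k(w)$. We claim that for bounded $k\ge1$,
\begin{equation}\label{eq:rec}
E_{k-1}\lea E_k+e^{dcT}.
\end{equation}

Condition on $\cA_{j-k}$. Let $w\in\Lambda_{j-k}$, and let $w'=(x',y')$ be its image in $\Lambda_{j-k+1}$. Decompose $w$ with respect to the marker $v_{j-k}$. Apply (P3) and Lemma \ref{lem:prob}, with $W_i=T^{O(1)}e^{-a_iT}(X_i^{k-1}+|y'|)$. Note that $|y'|\le|y|$, and that $R_i$ equals $\max(|y^\perp|,|y|e^{-pa_iT})$ up to a factor $T^{O(1)}$. We obtain
\begin{equation}\label{eq:onestep}
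\EE\big(\Phi_{k-1}(w')\mid\cA_{j-k}\big)\lea\prod_l\one\big[|y_l|\lea Y^k_l\big]\cdot\prod_i\frac{X_i^k}{Z_i}\one\big[|x_i^\perp|\lea Z_i\big],
\end{equation}
where $Z_i=\max(X_i^k,\,|y^\perp|,\,|y|e^{-pa_iT})$.

Fix a small constant $c_1>0$. If $|y^\perp|\ge c_1|y|$, then $Z_i\asymp X_i^k+|y|$, and the right side of \eqref{eq:onestep} is $\lea\Phi_k(w)$. These vectors give the term $E_k$.

If $|y^\perp|<c_1|y|$, all coordinates of $y$ are comparable, as those of $y(v_{j-k})$ are. So we may assume $|y|\lea Y_n^k$. Group these vectors by the dyadic sizes of $|y|$ and $|y^\perp|$, merging all sizes below $\min_iX_i^k$. There are $O(T^2)$ groups. Up to factors $T^{O(1)}$, each group lies in a tube as in Lemma \ref{lem:tube}, and has $\prod_iX_i^k/Z_i=\exp(-T\sum e_i)$. By that lemma and Lemma \ref{lem:count}(a), the group contributes $\lea\#(\Lambda_{j-k}\cap K')$. The box $K'$ is not random, and \eqref{eq:ind} holds for it by induction. This proves \eqref{eq:rec}.

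Finally choose $k$, depending only on $\ell$ and the weights, so that $X_i^k\le1$ for all $i$ and $Y_l^k\ge1$ whenever $b_l>0$. Then
\begin{equation}\label{eq:far}
E_k\lea1.
\end{equation}
Indeed, by (P1) the vectors with $|y|\le1$ contribute $\lea1$. For each of the $O(T)$ dyadic sizes $\rho\ge1$ of $|y|$, there are $\lea\rho^m\prod_lY_l^k$ relevant vectors, because all $Y_l^k\ge1$. Each has weight $\ll\prod_i(X_i^k/\rho)$. So they contribute $\lea\vol K=1$. Combining \eqref{eq:rec} and \eqref{eq:far} gives \eqref{eq:ind}.\qed

\section{Counting Competitors}\label{sec:compete}
A \emph{diagram} is a tuple $\bn=(n_1,\dots,n_m)$ of integers in $[0,n]$. It describes the entries $(i,l)$ with $l\le n_i$, which will be the entries no longer restricted by a given ball. Put $D_\bn=\sum_i\sum_{l\le n_i}\zeta_{il}$. For $T=j$ define
\[X_i=\exp\Big(T\sum_{l\le n_i}\zeta_{il}-pa_iT\Big),\qquad K_\bn=\{|y|\le1,\ |x_i|\le X_i\},\qquad V=\vol K_\bn=e^{(D_\bn-p)T}.\]

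\begin{prop}\label{prop:compete}
Let $\gamma>0$. Almost surely, for all large $j$ and all diagrams $\bn$,
\[\#(u_{A_j}\Lambda_j\cap K_\bn)\le e^{d\gamma j}\max(1,V).\]
\end{prop}

If all $n_i\ge1$, then all $X_i\ge1$ and the claim follows from (P1). So fix $\bn$ with some $n_i=0$. Proposition \ref{prop:boxes} does not apply directly, since $K_\bn$ is not balanced and always contains the image of the marker. Instead we will translate the parameter along a column that preserves the earlier markers. This turns the condition that a marker exists into a weight, namely the number of points in $K_\bn$.

\subsection{An Averaging Lemma}
Put $r_0=\min(1,V^{-1/d})$ and $r=r_0e^{-\gamma T}$. Let $\rho$ run over the numbers $2^\nu r\min_iX_i\le2r$ with $\nu\ge0$. The boxes
\[K_\rho=\{|y|\le\rho,\ |x_i|\le\max(\rho,rX_i)\}\]
are balanced. Let $\hat K_\rho$ be the dilate of $K_\rho$ of volume $1$. Let $\cG$ be the set of lattices $L$ such that:
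\begin{enumerate}[label=(\roman*)]
\item $\#(L\cap\hat K_\rho)\le e^{\gamma T/2d}$ for every $\rho$;
\item some $v\in L$ has $|x_i(v)|\le e^{-pa_iT}$ for all $i$, and $y(v)=sy$ with $y$ of type $j$ and $T^{-d-2}\le s\le1$;
\item $\#(L\cap K_\bn)>e^{d\gamma T}\max(1,V)$.
\end{enumerate}

\begin{lem}\label{lem:avg}
Let $\beta$ be a row vector with $|\beta|\ll1$ and $|\beta y|\gg1$ for all $y$ of type $j$. Let $A\in Q$ and the column $\omega\in\prod_i[-X_i,X_i]$ be uniform and independent, and put $B=A+\omega\beta$. Then for every $L\in X_d$,
\[\PP(u_BL\in\cG)\lea e^{-pT-\gamma T/2}.\]
\end{lem}
\begin{proof}
The maps $u_B^{\pm1}$ send each $K_\rho$ into a bounded dilate of itself. We may therefore assume that $L$ satisfies (i) up to a constant factor, as otherwise the probability is zero. By Lemma \ref{lem:count}(c), $\#^*(L\cap CK_\rho)\ll e^{\gamma T/2}\vol K_\rho$ for any constant $C$.

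Let $w\in L$, and let $\rho$ be the least of our values with $|y|\le\rho$. The event $u_Aw\in rK_\bn$ requires $w\in CK_\rho$, and has probability $\ll\prod_i\min(1,rX_i/\rho)$. Thus
\begin{equation}\label{eq:first}
\EE\,\#^*(u_AL\cap rK_\bn)\ll e^{\gamma T/2}\sum_\rho\rho^n\prod_irX_i\ll e^{\gamma T/2}r^dV.
\end{equation}

Now fix $A$ and put $N=\#(u_AL\cap K_\bn)$. The maps $u_{\omega\beta}^{\pm1}$ send $K_\bn$ into a bounded dilate of itself. So only $O(N)$ vectors of $u_AL$ can be sent to a vector as in (ii). For each of them, the probability over $\omega$ that this happens is
\[\lea\prod_ie^{-pa_iT}/X_i=e^{-pT}/V.\]
Moreover, (iii) for $u_BL$ forces $N\gg e^{d\gamma T}r_0^{-d}$. Since $\vol(r_0K_\bn)\le1$, Lemma \ref{lem:count}(a) and (b) give
\[N\ll r_0^{-d}e^{(d-1)\gamma T}\#(u_AL\cap rK_\bn).\]
So when (iii) holds, the last count is at least $2$, and we may replace $\#$ by $\#^*$ in it. Averaging over $A$ with \eqref{eq:first}, we get
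\[\PP(u_BL\in\cG)\lea\frac{e^{-pT}}V\cdot r_0^{-d}e^{(d-1)\gamma T}\cdot e^{\gamma T/2}r^dV=e^{-pT-\gamma T/2}.\qedhere\]
\end{proof}

\subsection{Strings of Markers}
Fix an integer $k_0\ge(n+1)/a_m$. Put $j'=j-k_0$ and condition on $\cA_{j'}$. Let $j'\le k\le j$. For each string $\bv=(\bv_{j'},\dots,\bv_{k-1})$ that can occur, let $P(\bv)$ be the set of matrices $A$ with
\[|(A-S_{j'})^{[t_{j'}]}|\le C,\qquad|x_i(g_{t_\nu}u_A\bv_\nu)|\le Ce^{-pa_iT}\quad(j'\le\nu<k,\ 1\le i\le m).\]
This is a product of convex sets, one for each row. We take the constant $C$ so large that, whenever the string occurs, all $S_\nu$ with $\nu\ge k$ satisfy these inequalities with $C/2$, and $S_k+Q^{[-t_k]}\subseteq P(\bv)$. This is possible by \eqref{eq:marker}. Normalize $\Leb$ so that the set $P(\emptyset)$ has measure $1$.

\begin{lem}\label{lem:mass}
The strings of length $k_0$ satisfy $\sum_\bv\Leb P(\bv)\lea e^{-k_0pT}$.
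\end{lem}
\begin{proof}
It suffices to show that $\sum_{\bv_k}\Leb P(\bv,\bv_k)\lea e^{-pT}\Leb P(\bv)$ for each string $\bv$ ending at $k-1$. Fix an outcome with this string. The set $(P(\bv)-S_k)^{[t_k]}$ contains $Q$. Let $\omega_i(y)$ be the length of its image under $E\mapsto(Ey)_i$, so that $|y|\le\omega_i(y)\le e^{O(T)}|y|$.

A possible next marker corresponds to a vector $(x,y)$ in the lattice $\Lambda_k$ of our outcome. It satisfies $T^{-O(1)}\le|y|\le1$ and $|x_i|\le1+\omega_i(y)$. A slab of relative width $\theta$ contains a proportion $O(\theta)$ of a convex body. So this marker cuts out a proportion $\ll\prod_ie^{-pa_iT}/\omega_i(y)$ of $P(\bv)$. By (P1), there are $\lea\prod_i\Omega_i$ such vectors with $\omega_i(y)\asymp\Omega_i$ for all $i$. Sum over the $O(T^m)$ dyadic choices of the $\Omega_i$.
\end{proof}

\begin{proof}[Proof of Proposition \emph{\ref{prop:compete}}]
The lattice $u_{A_j}\Lambda_j=g_{t_j}u_{S_{j+1}}\Lambda$ always satisfies (ii). By Proposition \ref{prop:boxes} and Markov's inequality, it satisfies (i) except with exponentially small probability. By the Borel--Cantelli lemma it is enough to show that it lies in $\cG$ with probability $\lea e^{-\gamma T/2}$.

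Let $\Gamma=\{A:g_{t_j}u_A\Lambda\in\cG\}$. By (P3), given $\cA_{j'}$ the matrix $S_{j+1}$ has density $\lea e^{(k_0+1)pT}$. It lies in $P(\bv)$, where $\bv=(\bv_{j'},\dots,\bv_{j-1})$. In view of Lemma \ref{lem:mass}, it remains to prove that for each such string
\begin{equation}\label{eq:goal}
\Leb(\Gamma\cap P(\bv))\lea e^{-pT-\gamma T/2}\Leb P(\bv).
\end{equation}

Put $\sigma_k=t_j-t_{j-k}$. At time $t_j$ the marker $\bv_{j-k}$ has $y$-part $s_{j-k}y_k^{[\sigma_k]}$, where $y_k$ has type $j-k$. Define a row vector $\beta$ by
\[\beta y=\exp\Big(T\sum_l(l-1)b_l\Big)\det\big(y,\,y_1^{[\sigma_1]},\dots,y_{n-1}^{[\sigma_{n-1}]}\big).\]
By Lemma \ref{lem:det}, $\beta$ satisfies the hypotheses of Lemma \ref{lem:avg}. Moreover, $\beta y_k^{[\sigma_k]}$ vanishes for $1\le k<n$ and is $O(e^{-T})$ for $n\le k\le k_0$.

Let $\mathcal R$ be the symmetric set of matrices $B^{[-t_j]}$, with $B$ as in Lemma \ref{lem:avg}. Recall that $X_i\le e^{((n-p)a_i+1)T}$. So translation by an element of $\mathcal R$ changes $x_i(g_{t_{j-k}}u_A\bv_{j-k})$ by
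\[\ll e^{-ka_iT}\big(1+\one[k\ge n]\,X_ie^{-T}\big)\ll e^{-pa_iT}.\]
By the choice of $k_0$, it changes $A^{[t_{j'}]}$ by $O(1)$. Hence $S_j+c\mathcal R\subseteq P(\bv)$ for a constant $c>0$, where $S_j$ comes from any outcome with this string. By convexity, $\Leb(P(\bv)-\mathcal R)\ll\Leb P(\bv)$. Fubini's theorem gives
\[\Leb(\Gamma\cap P(\bv))\le\int_{P(\bv)-\mathcal R}\PP\big(u_Bg_{t_j}u_A\Lambda\in\cG\big)\,dA,\]
and Lemma \ref{lem:avg} yields \eqref{eq:goal}.
\end{proof}

\section{Computation of the Dimension --- Proof of Theorem \ref{thm:U}}\label{sec:dim}
\begin{lem}\label{lem:cramer}
Let $T=j>j_0+n$ and let $\bn$ be a diagram. Suppose that two outcomes, with limits $S_\infty$ and $S_\infty'$, have the same markers $\bv_{j-n},\dots,\bv_{j-1}$. Suppose also that $B=(S'_\infty-S_\infty)^{[t_j]}$ satisfies $|B_{il}|\le2e^{-\zeta_{il}T}$ for $l>n_i$. Then $|B_{il}|\lea X_i$ for all $i,l$.
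\end{lem}
\begin{proof}
For $l>n_i$ this is immediate. Let $r=n_i\ge1$, and use the notation $y_k$, $\sigma_k$ of the previous proof. By \eqref{eq:marker} for both outcomes, and by (P2),
\[\Big|\sum_{l\le r}B_{il}\,\big(y_k^{[\sigma_k]}\big)_l\Big|\lea e^{(k-p)a_iT}\qquad(1\le k\le r),\]
since the omitted terms with $l>r$ are bounded. By Lemma \ref{lem:det}, the determinant of this system has size $\exp(-T\sum_{l\le r}lb_l)$, and its minors of order $r-1$ are $\ll\exp(-T\sum_{l\le r}(l-1)b_l)$. Cramer's rule gives
\[|B_{il}|\lea\exp\big(T((r-p)a_i+b_1+\dots+b_r)\big)=X_i.\qedhere\]
\end{proof}

Fix $\gamma>0$. Choose $j_1>j_0+n$ and an event of positive probability on which the bound of Proposition \ref{prop:compete} holds for all $j\ge j_1$ and the markers $\bv_j$ with $j<j_1$ are constant. Call the outcomes in this event \emph{good}. Let $\mu$ be the law of $S_\infty$ restricted to the good outcomes.

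Consider a ball of radius $e^{-s}$ for the maximum norm. Let $J$ be the least index with $t_J\ge s/\zeta_{mn}$, so that $J=O(\sqrt s)$ and $t_J=O(s)$. Put
\[D(t)=\sum_{i,l}\zeta_{il}\one[\zeta_{il}t>s].\]
We count the strings $(\bv_j)_{j<J}$ of good outcomes with $S_\infty$ in the ball.

Let $j_1\le j<J$. Fix the markers before step $j$, and one such outcome that has them. Let $\bn$ be the diagram with $n_i=\#\{l:\zeta_{il}t_{j+1}>s\}$. Any other such outcome with these markers satisfies the hypotheses of Lemma \ref{lem:cramer}. So its marker $\bv_j'$ satisfies $g_{t_j}u_{S_\infty}\bv_j'\in j^{O(1)}K_\bn$. The lattice $g_{t_j}u_{S_\infty}\Lambda$ equals $u_Eu_{A_j}\Lambda_j$, with $|E_{il}|\ll X_i$. By Lemma \ref{lem:count}(a) and Proposition \ref{prop:compete}, the number of possibilities for $\bv'_j$ is at most
\[j^{O(1)}\exp\big(d\gamma j+(D(t_{j+1})-p)^+j\big).\]
As $D$ is monotone and bounded, the number of strings is at most
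\begin{equation}\label{eq:strings}
\exp\Big(\int_0^{t_J}(D(t)-p)^+dt+d\gamma t_J+o(s)\Big).
\end{equation}

Now fix one string, and apply Lemma \ref{lem:cramer} with $j=J$ and all $n_i=n$. It confines $S_\infty$, and hence $S_J$, to a set of Lebesgue measure $e^{-dt_J+O(J)}$. By (P3), the joint density of $(A_j)_{j<J}$ is at most $e^{pt_J+o(s)}$. Since $S_J$ is $A_{j_0}$ plus a function of the other steps, its density obeys the same bound. So the string has probability at most $e^{-(d-p)t_J+o(s)}$.

To combine this with \eqref{eq:strings}, write $(D-p)^+-(d-p)=(p-D)^+-(d-D)$. We have
\[\int_0^{t_J}(d-D(t))\,dt=mns,\qquad\int_0^{t_J}(p-D(t))^+dt=\max_{t\ge0}\Big(pt-\sum_{i,l}(\zeta_{il}t-s)^+\Big)=\kappa(p)s.\]
Therefore the $\mu$-measure of the ball is at most
\[\exp\big(-(mn-\kappa(p))s+O(\gamma)s+o(s)\big),\]
uniformly in its center. Apply the mass distribution principle and let $\gamma\to0$. This shows that $\Esc_p(U,\Lambda)$ has Hausdorff dimension at least $mn-\kappa(p)$, and that the same holds for $\Sing(U,\Lambda)$ when $p=1$. Together with Section \ref{sec:upper}, this proves Theorem \ref{thm:U}.\qed

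\section{General Flows --- Proof of Theorem \ref{thm:H}}\label{sec:zero}
\subsection{Zero Weights}
Suppose that $b_n=0$. Write $y=(y^-,y^0)$, where $y^0\in\RR^{n_0}$ collects the coordinates with $b_l=0$. Let $U'\subset H$ be the abelian group of maps
\[u'_M(x,y^-,y^0)=(x,\,y^-,\,y^0+My^-).\]
It normalizes $U$. Define $M^{[t]}$ by conjugation, as before. We add independent noise from $U'$ to the process. This will supply the two facts for which we used $b_n>0$.

Let the $M_j$ be independent and uniform in a small fixed cube around $0$. Put $\bar M_j=\sum_{\nu\ge j}M_\nu^{[t_j-t_\nu]}$. We take the cube so small that $u'_{M_j}$ and $u'_{\bar M_j}$ send $\cB_j(\delta_0)$ into $\cB_j(3\delta_0)$ and change norms by a factor of at most $2$.

\begin{lem}\label{lem:dense}
Let $C_0$ and $T$ be large, and let $\lambda_1(L)\ge T^{-d-1}$. Then $u'_{M_j}L$ is $T$-dense with probability at least $1-T^{-2}$.
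\end{lem}
\begin{proof}
By transference \eqref{eq:mink}, it suffices that the dual lattice has no nonzero vector with $|y^0|\ll T^{d+2}$ and $|x|,|y^-|\ll T^{-C_0}$. On dual vectors $u'_M$ acts by $y^-\mapsto y^--M^{\mathsf T}y^0$. There are $T^{O(1)}$ candidates in $L^*$, and each has $|y^0|\ge T^{-O(1)}$. These exponents do not depend on $C_0$. Each candidate becomes such a vector with probability at most $T^{O(1)-C_0}$.
\end{proof}

Start as in Subsection \ref{sub:process}, and denote the lattices and markers by $\Lambda_j^\flat$ and $v_j^\flat$. At step $j$, stop if $u'_{M_j}\Lambda_j^\flat$ is not $j$-dense. Otherwise apply Lemma \ref{lem:join} to this lattice and to $u'_{M_j}v_j^\flat$. Choose $A_j^\flat$ and $v_{j+1}^\flat$ as before, with $\Lambda^\flat_{j+1}=g_ju_{A_j^\flat}u'_{M_j}\Lambda_j^\flat$. By Lemma \ref{lem:dense}, the process never stops with probability at least $1/2$. Now put
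\[\Lambda_j=u'_{\bar M_j}\Lambda_j^\flat,\qquad v_j=u'_{\bar M_j}v_j^\flat,\qquad u_{A_j}=u'_{\bar M_j-M_j}\,u_{A_j^\flat}\,(u'_{\bar M_j-M_j})^{-1}.\]
Then $\Lambda_{j+1}=g_ju_{A_j}\Lambda_j$. The linear map $A_j^\flat\mapsto A_j$ preserves volume and is exponentially close to the identity. It sends $\Sigma(u'_{M_j}v_j^\flat,\eps_j)\cap\frac12Q$ into $\Sigma(v_j,\eps_j)$.

Include the entire sequence $(M_\nu)$ in every $\cA_j$. Then (P1)--(P3) hold until the process stops, with initial lattice $u'_{\bar M_{j_0}}\Lambda$. We count quantities that are undefined because of stopping as zero. Sections \ref{sec:boxes}--\ref{sec:dim} use only (P1)--(P3), except for \eqref{eq:far}, which we now prove again.

The matrix $\bar M_{j-k}$ is independent of $\Lambda^\flat_{j-k}$ and has bounded density. On the support of $\Phi_k$ we have $|y^0|\lea e^{rT}\le1$. So the vectors with $|y^-|\le1$ contribute $\lea1$ to $E_k$. For each dyadic size $\rho\ge1$ of $|y^-|$, a relevant vector of $\Lambda_{j-k}^\flat$ has $|x|,|y^0|\lea\rho$. There are $\lea\rho^{m+n_0}\prod_{b_l>0}Y_l^k$ such vectors. Each acquires $|y^0|\lea e^{rT}$ with probability $\lea(e^{rT}/\rho)^{n_0}$, and then has weight $\ll\prod_i(X_i^k/\rho)$. The contribution is again $\lea\vol K=1$.

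Thus Proposition \ref{prop:compete} holds almost surely. For a set of sequences $(M_\nu)$ of positive probability, the event that the process never stops and satisfies that proposition has positive conditional probability. Section \ref{sec:dim} applies conditionally on each such sequence. Since $\bar M_{j_0}$ has a density, we obtain the following statement.
\begin{equation}\label{eq:slices}
\begin{gathered}
\text{For every $\Lambda$, the set of $M$ for which $\Esc_p(U,u'_M\Lambda)$ has Hausdorff}\\
\text{dimension at least $mn-\kappa(p)$ has positive outer measure.}
\end{gathered}
\end{equation}
For $p=1$ the same holds for $\Sing$.

\subsection{Slicing}
We use the following consequence of \cite[Theorem 7.7]{Ma}. Suppose that the sections of a set $E\subseteq\RR^k\times\RR^l$ have Hausdorff dimension at least $\sigma$ over a subset of $\RR^k$ of positive outer measure. Then $E$ has Hausdorff dimension at least $k+\sigma$.

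If $b_n>0$, slice $H$ by the cosets $Uh$, and apply Theorem \ref{thm:U} to the lattices $h\Lambda$. If $b_n=0$, first slice $UU'$ by the cosets of $U$. By \eqref{eq:slices}, the parameters in $UU'$ with the required behavior have Hausdorff codimension at most $\kappa(p)$, for every lattice. Then slice $H$ by the cosets of $UU'$.

In both cases $\Esc_p(H,\Lambda)$ has Hausdorff dimension at least $\dim H-\kappa(p)$, and the same holds for $\Sing(H,\Lambda)$ when $p=1$. The charts \eqref{eq:chart} carry this bound to $X_d$. Together with Section \ref{sec:upper}, this proves Theorem \ref{thm:H}.\qed

\end{document}
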